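\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\pb}{\mathbf{p}}
\newcommand{\qb}{\mathbf{q}}
\newcommand{\rb}{\mathbf{r}}
\newcommand{\uG}{\underline{\Gamma}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Spec}{\operatorname{Spec}}
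\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}
\title[Representations of symplectic reflection algebras]{Finite dimensional representations of symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We classify the irreducible finite dimensional modules and the primitive ideals of the symplectic reflection algebra $H_{1,c}$ for every finite subgroup of $\operatorname{Sp}_{2n}(\C)$ and every $c$. The modules and their characters are produced from the irreducible representations of the group by a finite sequence of reflections, prescribed by the zeros of the Pfaffian of the defining relations. The same procedure decides exactly when $H_{1,c}$ is simple.
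\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting}
This paper classifies the irreducible finite dimensional modules over an arbitrary symplectic reflection algebra (SRA) with $t=1$.

Let $(V,\omega)$ be a complex symplectic space of dimension $2n$ and let $\Gamma\subset\operatorname{Sp}(V)$ be a finite group. Call $s\in\Gamma$ a symplectic reflection if $\dim\im(s-1)=2$, and let $\omega_s$ be the pull-back of $\omega$ under the projection of $V$ onto $\im(s-1)$ along $V^s$. Let $\cf$ be the space of conjugation invariant functions on the set of symplectic reflections. For $(t,c)\in\pf:=\C\oplus\cf$ put
$$\kappa_{t,c}:=t\omega+\sum_s c(s)\,\omega_s\otimes s\in\textstyle\bigwedge^2V^*\otimes\C\Gamma.$$
The SRA $H_{t,c}$ of Etingof and Ginzburg, \cite{EG}, is the quotient of $T(V)\#\Gamma$ by the relations $[v,w]=\kappa_{t,c}(v,w)$. It is a filtered deformation of $\Hb:=SV\#\Gamma$. We write $H_c$ for $H_{1,c}$.

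In \cite{Lo1} Losev reduced the description of the primitive ideals of $H_c$ to that of the irreducible finite dimensional modules over smaller SRA's, and proved, following Etingof, that $H_c$ is simple for general $c$. This leaves two questions. What are the irreducible finite dimensional modules? For which $c$ exactly is $H_c$ simple? We answer both, uniformly in $\Gamma$.

The answer is expressed through the Pfaffian of the relations. This is the central element $\Pf(t,c)\in\C\Gamma$ defined by the equality
$$\kappa_{t,c}^n=\omega^n\otimes\Pf(t,c)$$
in the algebra $\bigwedge V^*\otimes\C\Gamma$. A class function $\xi$ on $\Gamma$ gives a homogeneous polynomial of degree $n$ on $\pf$,
\begin{equation}\label{eq:Z}
Z_\xi(t,c):=\xi(\Pf(t,c))=t^n\xi(1)+t^{n-1}\sum_sc(s)\xi(s)+\ldots.
\end{equation}
Let $K(\Gamma)$ be the lattice of virtual characters. We call $c$ {\it rational} if $\sum_sc(s)\xi(s)\in\Q$ for all $\xi\in K(\Gamma)$. The rational parameters form a $\Q$-form of $\cf$.

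The results are stated in the next two subsections. Section \ref{S_Pf} contains elementary facts about Pfaffians and reflections. Section \ref{S_HC} studies translation bimodules by means of the restriction functors of \cite{Lo1}. In Section \ref{S_mod} we relate reflections to simple modules in large characteristic. Section \ref{S_proofs} finishes the proofs.

\subsection{Reflections}\label{SS_refl}
We work in the bounded homotopy category of finitely generated graded projective $\Hb$-modules, and $\Hom$ will include morphisms of all degrees. An object $P$ has a class $[P]\in K(\Gamma)$, normalized by $[\Hb\otimes_\Gamma\tau]=\tau$.

Let $(P_i)$ be a collection of objects indexed by $\Irr\Gamma$, and let $J\subset\Irr\Gamma$. For $i\in J$ take the minimal left approximation $P_i\to E_i$ by the objects $P_j$, $j\notin J$. In other words, $E_i$ is a finite sum of grading shifts of these $P_j$, every morphism from $P_i$ to such a $P_j$ factors through $E_i$, and $E_i$ is as small as possible. The {\it mutation at $J$} replaces each $P_i$, $i\in J$, with the cone of $P_i\to E_i$. A {\it seed} is a collection obtained by mutations from the initial seed $(\Hb\otimes_\Gamma\tau)_{\tau\in\Irr\Gamma}$. Given integers $0\leqslant k_i\leqslant n$, the {\it reflection of type $(k_i)$} is the mutation at $\{i\mid k_i\geqslant1\}$, followed by the mutation at $\{i\mid k_i\geqslant2\}$, and so on.

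The classes $[P_i]$ of a seed form a basis of $K(\Gamma)$. Let $(\alpha_i)$ be the dual basis. Fix a rational parameter $c$ and attach to the seed the polynomials
$$z_i(u):=Z_{\alpha_i}(1,uc).$$
Now start with the initial seed at $u=0$ and let $u$ increase. Whenever $u$ reaches a zero of one of the current polynomials, apply the reflection of type $(k_i)$, where $k_i$ is the order of vanishing of $z_i$ at that point, and continue with the new seed. The points where this happens are called {\it walls}.

\subsection{Classification}
Here is our main result.

\begin{Thm}\label{Thm:main}
Let $c$ be rational. The polynomials $z_i$ are positive between the walls, the walls are rational, and every bounded interval contains finitely many of them. Let $(P_i)$ be the seed obtained after crossing all walls smaller than $1$, and let $k_i$ be the order of vanishing of its polynomial $z_i$ at $u=1$.
\begin{enumerate}
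\item The irreducible finite dimensional $H_c$-modules are in bijection with the indices $i$ such that $k_i=n$. The module corresponding to $i$ has $\Gamma$-character $\alpha_i$ and dimension $z_i(0)$.
\item The Gelfand--Kirillov dimensions of the prime quotients of $H_c$ are exactly the numbers $2(n-k_i)$. In particular, $H_c$ is simple if and only if $1$ is not a wall.
\item The complexes $P_i$ deform to projective $H_c$-modules whose sum is a generator.
\end{enumerate}
\end{Thm}

For instance, the first non-simple algebra on the ray $\{H_{uc}\mid u>0\}$ occurs at the first $u$ for which $\Pf(1,uc)$ is not invertible in $\C\Gamma$.

An arbitrary parameter can be replaced with a rational one.

\begin{Thm}\label{Thm:all}
Let $c\in\cf$ and let $\Pi$ be the smallest rational affine subspace containing $c$. There is a rational $c'\in\Pi$ such that, for every character $\alpha$ listed in Theorem \ref{Thm:main}(1) for $c'$, the polynomial $Z_\alpha$ vanishes to order $n$ at $(1,c)$. For any such $c'$, taking $\Gamma$-characters is a bijection from the set of irreducible finite dimensional $H_c$-modules onto this list.
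\end{Thm}

A {\it parabolic subgroup} $\uG\subset\Gamma$ is the stabilizer of a vector. It acts on the symplectic complement to $V^{\uG}$, and we write $\underline{H}_c$ for the resulting SRA. The two theorems, together with \cite[Theorem 1.3.1]{Lo1} and Ginzburg's irreducibility theorem, \cite{Gi}, give the following.

\begin{Cor}
For every $c$, the primitive ideals of $H_c$ are in bijection with the $\Gamma$-conjugacy classes of pairs $(\uG,\alpha)$, where $\uG$ is a parabolic subgroup and $\alpha$ belongs to the list of characters that Theorems \ref{Thm:main} and \ref{Thm:all} produce for $\underline{H}_c$.
\end{Cor}

The classification is a finite algorithm rather than a closed formula. Each step is a computation with graded modules over a polynomial ring. We do not prove that the multiplicities occurring in the $E_i$ can be read off from the character table.

\begin{Ex}
Let $\Gamma=S_3$ act on the double of its reflection representation $\mathfrak{h}$, and take $c=-2$, so that $u$ is the usual Cherednik parameter. The initial polynomials, for $\mathrm{triv},\mathfrak{h},\mathrm{sgn}$, are
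$$(1-3u)^2,\qquad 2-9u^2,\qquad (1+3u)^2.$$
The first wall is $1/3$, and it carries a one-dimensional module. After the reflection the $\alpha_i$ are $\mathrm{triv}$, $\mathfrak{h}+\mathrm{triv}$, $\mathrm{sgn}-3\,\mathrm{triv}$, with polynomials
$$(1-3u)^2,\qquad 3-6u,\qquad -2+24u-18u^2.$$
The next wall is $1/2$. The zero there is simple, so the algebra is not simple but has no finite dimensional modules. The next seed contains $\alpha=\mathfrak{h}+2\,\mathrm{triv}$ with polynomial $(2-3u)^2$, which gives the four-dimensional module at $2/3$. This agrees with \cite{BEG}.
\end{Ex}

\subsection{Earlier work}
For $n=1$ the classification is due to Crawley-Boevey and Holland, \cite{CBH}. Our reflections then become their reflection functors, in the tilting form of \cite{IR}. Gan extended those functors to wreath products, \cite{Ga}. For rational Cherednik algebras much is known through the category $\Oc$: see \cite{BEG} for type $A$, \cite{SV} for $G(r,1,n)$ and \cite{LS} for Coxeter groups. Bezrukavnikov and Losev, \cite{BL1}, count finite dimensional modules for a class of quantized quiver varieties. A general SRA has neither a category $\Oc$ nor a symplectic resolution, and, as far as we know, no classification valid for all $\Gamma$ was available.

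The idea that t-structures coming from characteristic $p$ are governed by vanishing orders of polynomials is due to Anno, Bezrukavnikov and Mirkovi\'c, \cite{ABM}. They treat Slodowy varieties and state a conjecture of Bezrukavnikov and Okounkov for symplectic resolutions. Zhao studied this structure for cyclotomic Cherednik algebras, \cite{Zh}. Our reflections are perverse tilts in the sense of Chuang and Rouquier. Proposition \ref{Prop:WC} is a form of the perversity of wall-crossing, proved for resolutions in \cite{BL1,Lo2} and sketched for SRA's in \cite{Lo4}. We give a complete proof of what we use. The link between dimension growth and primitive ideals goes back to \cite{BL2}. Finally, Lemma \ref{Lem:rot} is a variant of Griffeth's non-abelian Hodge theorem, \cite{Gr1,Gr2}.

\subsection{Conventions and notation}
We put $R:=(SV)^\Gamma$ and write $e\in\C\Gamma$ for the averaging idempotent. The {\it rank} of an element or a subgroup of $\Gamma$ is half the codimension of its fixed space in $V$. Objects attached to a parabolic subgroup are underlined. We write $[L]$ for the $\Gamma$-character of a finite dimensional module or complex; in characteristic prime to $|\Gamma|$ this is the Brauer character. We fix a $\overline{\Q}$-form of $(V,\omega,\Gamma)$.

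\section{Pfaffians and seeds}\label{S_Pf}
\subsection{Content of the section}
Subsection \ref{SS_traces} relates the Pfaffian to parabolic subgroups and to traces. Subsection \ref{SS_t} describes the effect of a reflection on the t-structure of a seed.

\subsection{The Pfaffian and traces}\label{SS_traces}
Let $A$ be an algebra with a homomorphism $\C\Gamma\to A$. The form $\omega_s$ is a volume form on the annihilator of $V^s$, so $\omega_s\wedge s\beta=\omega_s\wedge\beta$ for all $\beta\in\bigwedge V^*$. Consequently,
\begin{equation}\label{eq:central}
\text{each $\kappa_{\pb}$, $\pb\in\pf$, commutes with }(\textstyle\bigwedge V^*\otimes A)^\Gamma.
\end{equation}

\begin{Lem}\label{Lem:Pf}
\begin{enumerate}
\item If $\gamma$ has rank $k$, then its coefficient in $\Pf(t,c)$ is $t^{n-k}$ times a homogeneous polynomial of degree $k$ in $c$.
\item If $\uG$ is parabolic of rank $k$ and $\xi$ is a class function on $\uG$, then $Z_{\Ind\xi}=|\Gamma:\uG|\,t^{n-k}\underline{Z}_\xi$.
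\item If $\xi$ is the restriction to $\Gamma$ of a trace on $H_{\pb}$, then $Z_\xi$ is invariant under translations by $\C\pb$. For $\pb=(1,c)$ this gives $Z_\xi(1,uc)=\xi(1)(1-u)^n$.
\item A trace on $H_c$ is determined by its restriction to $\Gamma$. Hence the characters of the irreducible finite dimensional $H_c$-modules are linearly independent in $K(\Gamma)$.
\end{enumerate}
\end{Lem}
\begin{proof}
If the sum of the spaces $\im(g_i-1)$ is direct, then $V^{g_1\cdots g_k}=\bigcap V^{g_i}$, because $g_1\cdots g_k-1=\sum_i(g_i-1)g_{i+1}\cdots g_k$. This applies to $s_1,\ldots,s_k$ whenever $\omega_{s_1}\wedge\ldots\wedge\omega_{s_k}\neq0$, and (1) follows. It also shows that such a product $s_1\cdots s_k$ lies in $\uG$ only if all its factors do. So the part of $\Pf$ supported on $\uG$ is $t^{n-k}\underline{\Pf}$, which gives (2).

For (3), let $x\in V^*\otimes H_{\pb}$ be the tautological element. The relations say that $x^2=\kappa_{\pb}$. By (\ref{eq:central}), for any $\qb$ the element $2\kappa_{\pb}\kappa_{\qb}^{n-1}$ is the supercommutator $[x,x\kappa_{\qb}^{n-1}]$, so it is killed by the trace. Thus the derivative of $Z_\xi$ along $\pb$ is zero.

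Assertion (4) is essentially in \cite{KT}; here is the argument. Embed $SV$ into $H_c$ by symmetrization, and take a trace vanishing on $\Gamma$. We show that it kills $f\gamma$ for $f\in S^dV$, by induction on $d$ and then on $\dim V^\gamma$. For $g\in S^{d-1}V$ we have $[v,g\gamma]\equiv(v-\gamma v)g\gamma$ modulo lower degree, so we may assume that $f\in S^d(V^\gamma)$. Such $f$ are spanned by the Poisson brackets $\{v,g\}$ with $v\in V^\gamma$, $g\in S^{d+1}(V^\gamma)$. Now
$$[v,g\gamma]\equiv\{v,g\}\gamma+\sum_sf_s\,s\gamma,\qquad f_s\in S^dV,$$
where only those $s$ with $\omega_s|_{V^\gamma}\neq0$ occur. For them $\im(s-1)\cap\im(\gamma-1)=0$, so $V^{s\gamma}=V^s\cap V^\gamma$ is smaller than $V^\gamma$.
\end{proof}

\subsection{The t-structure of a seed}\label{SS_t}
By the theory of silting mutation, \cite[Section 2]{AI}, the members of a seed are indecomposable and pairwise non-isomorphic up to grading shifts, they generate the homotopy category, and their sum $P$ satisfies $\Hom(P,P[l])=0$ for $l>0$. The algebra $\Hb$ is a symmetric Cohen--Macaulay order over the Gorenstein ring $R$. So $\RHom(P,P)$ is isomorphic to its derived $R$-dual, and the vanishing holds for $l<0$ as well. Thus $P$ is a tilting complex.

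Let $\Dc\subset D^b(\Hb\text{-mod})$ consist of the complexes with cohomology supported at $0\in\Spec R$. The functor $\RHom(P,\bullet)$ defines a bounded t-structure on $\Dc$ whose heart has finite length. Its simple objects $S_i$ satisfy $\dim\Hom(P_j,S_i[l])=\delta_{ij}\delta_{l0}$. In particular, $[S_i]=\alpha_i$.

\begin{Lem}\label{Lem:tilt}
Let $P'$ be the reflection of $P$ of type $(k_i)$. An object $G\in\Dc$ lies in $\Dc^{\geqslant0}$ for the t-structure of $P'$ if and only if, for every $j$, the cohomology $H^{-j}(G)$ for the t-structure of $P$ has only composition factors $S_i$ with $k_i\geqslant j$.
\end{Lem}
\begin{proof}
Call $E$ good if $\Hom(E,G[l])=0$ for $l<0$. Good objects are closed under extensions and under $[1]$. We must show that all $P'_i$ are good if and only if all $P_i[k_i]$ are good. We prove this for the indices with $k_i\leqslant k$, by induction on $k$.

Suppose that $P'_j$ is good whenever $k_j<k$, and let $k_i=k$. The mutation triangles give a triangle $E\to P'_i\to P_i[k]\to E[1]$, where $E$ is an iterated extension of objects $P'_j[l]$ with $k_j<k$ and $l\geqslant0$. Both $E$ and $E[1]$ are good. Hence $P'_i$ is good if and only if $P_i[k]$ is.
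\end{proof}

\section{Harish-Chandra bimodules}\label{S_HC}
\subsection{Content of the section}
In Subsection \ref{SS_mult} we evaluate the Pfaffian on the multiplicities of Harish-Chandra bimodules. Subsection \ref{SS_trans} introduces translations along a rational line, and Subsection \ref{SS_char} computes their effect on the polynomials $Z_\xi$. Subsection \ref{SS_WC} deals with the translation from a very negative parameter to a very positive one.

\subsection{Multiplicities}\label{SS_mult}
Let $M$ be a finitely generated module over $H_c$ or $eH_ce$, with a good filtration. Its {\it level} $\ell(M)$ is half the codimension of the support of $\gr M$ in $\Spec R$. So $M$ has Gelfand--Kirillov dimension $2(n-\ell(M))$. If $\ell(M)\geqslant k$, let $\mu_k(M)$ be the sum of the lengths of $\gr M$ at the points of codimension $2k$. When $M$ is a right module with a commuting left action of $\Gamma$, the same construction gives a character $\eta_k(M)\in K(\Gamma)$ of dimension $\mu_k(M)$. Both invariants are additive in exact sequences. A bimodule that is finitely generated on both sides has the same level on both sides, and this is also the level of the quotient of either algebra by the corresponding annihilator, \cite[Chapter 5]{KL}.

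Modulo $\hbar^2$, the Rees algebra of $H_c$ is $\Hb[\hbar]/(\hbar^2)$. A bimodule is {\it Harish-Chandra} (HC) if it has a good filtration such that the left and right actions of $R$ on its Rees bimodule modulo $\hbar^2$ coincide. This restates the definition in \cite[Subsection 3.4]{Lo1}, and it makes sense for the algebras $eH_ce$ too. An HC bimodule is finitely generated on both sides, with the same multiplicities, and its support is a union of symplectic leaves. Subquotients of HC bimodules are HC. So are the $\Tor$'s and $\Ext$'s between them: form these for the Rees bimodules and use the long exact sequence for the reduction modulo $\hbar^2$.

Let $\uG$ be the stabilizer of $b\in V^*$. In \cite[Subsections 3.6, 3.9, 3.10]{Lo1} Losev constructs an exact monoidal functor $M\mapsto M_\dagger$ from HC $H_c$-$H_{c'}$-bimodules to HC $\underline{H}_c$-$\underline{H}_{c'}$-bimodules. By its construction, for matching good filtrations the completion of $\gr M$ at the orbit of $b$ is
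\begin{equation}\label{eq:slice}
\C\Gamma\otimes_{\uG}\bigl(S(V^{\uG})\otimes\gr M_\dagger\bigr)^{\wedge_0}\otimes_{\uG}\C\Gamma.
\end{equation}

\begin{Prop}\label{Prop:mult}
Let $M$ be an HC $H_c$-$H_{c'}$-bimodule of level $k$ and put $\eta=\eta_k(M)$. Then $\eta$ vanishes on the elements of rank greater than $k$, and
$$Z_\eta(1,uc)=\mu_k(M)(1-u)^k.$$
There is also $\eta'\in K(\Gamma)$ with $Z_{\eta'}(1,uc')=\mu_k(M)(1-u)^k$.
\end{Prop}
\begin{proof}
The leaves of codimension $2k$ correspond to the conjugacy classes of parabolic subgroups of rank $k$. For these subgroups $M_\dagger$ is finite dimensional, and (\ref{eq:slice}) gives $\eta=\sum|\Gamma:\uG|\Ind[M_\dagger]$. Apply (2) and (3) of Lemma \ref{Lem:Pf}. To get $\eta'$, use the trace of the right action on $M_\dagger$ in place of the left one.
\end{proof}

\subsection{Translations}\label{SS_trans}
From here until the end of Subsection \ref{SS_proof1} we fix a nonzero rational parameter $\chi$. We are free to replace it with a positive integer multiple. Put
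$$\Hc_\sigma:=H_{\sigma\chi},\qquad A_\sigma:=e\Hc_\sigma e,\qquad z_\xi(u):=Z_\xi(1,u\chi).$$
Let $\mathbf{H}$ be the SRA over $\C[\boldsymbol{\sigma}]$ with parameter $(1,\boldsymbol{\sigma}\chi)$, where $\boldsymbol{\sigma}$ is a variable. The next proposition collects known results.

\begin{Prop}\label{Prop:A}
After replacing $\chi$ with a multiple, one can find:
\begin{itemize}
\item A Gorenstein variety $Y$, projective, birational and semismall over $\Spec R$, with $H^{>0}(Y,\Oc)=0$, and an ample line bundle on $Y$ whose section ring $\Rc=\bigoplus_{m\geqslant0}\Rc_m$ is generated by $\Rc_1$ over $\Rc_0=R$.
\item A graded algebra $\Ab=\bigoplus_{m\geqslant0}\Ab_m$, flat over $\C[\boldsymbol{\sigma}]$, with $\Ab_0=e\mathbf{H}e$ and $\boldsymbol{\sigma}a=a(\boldsymbol{\sigma}+m)$ for $a\in\Ab_m$.
\end{itemize}
The specializations $A_{\sigma+m,\sigma}:=\Ab_m/\Ab_m(\boldsymbol{\sigma}-\sigma)$ are HC $A_{\sigma+m}$-$A_\sigma$-bimodules with $\gr A_{\sigma+m,\sigma}=\Rc_m$, compatibly with products.
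\end{Prop}
\begin{proof}
See \cite[Subsections 2.2, 2.3, 3.2]{Lo4} for the facts used here. Let $X$ be a $\Q$-factorial terminalization of $\Spec R$; it is semismall. By \cite[Subsection 3.7]{Lo3}, an affine isomorphism $\cf\cong H^2(X^{reg},\C)$ identifies the family $eH_ce$ with the global sections of the universal quantization of $X$. Its linear part is given by the McKay correspondence for the parabolic subgroups of rank one, so it sends rational parameters to $\operatorname{Pic}(X)\otimes\Q$. The algebra of global sections does not depend on $X$ and carries an action of the Namikawa--Weyl group.

By \cite{Na}, after changing $X$ and applying an element of this group, we may assume that $\chi$ is nef. A multiple of $\chi$ is then the class of a globally generated line bundle whose section ring $\Rc$ is generated in degree one. Take $Y=\operatorname{Proj}\Rc$, a crepant partial resolution. The line bundle quantizes to a bimodule that shifts the parameter by $\chi$. Restrict the tensor powers of this bimodule to our line and let $\Ab_m$ be their global sections. These are HC. They are flat and have the stated associated graded because nef line bundles on $X$ have no higher cohomology, by the Kawamata--Viehweg theorem.
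\end{proof}

Put $\mathbf{B}_m:=\mathbf{H}e\otimes_{\Ab_0}\Ab_m\otimes_{\Ab_0}e\mathbf{H}$, and let $B_{\sigma+m,\sigma}$ be its specializations. Call $\sigma$ {\it spherical} if $\Hc_\sigma e\Hc_\sigma=\Hc_\sigma$. Let $\Sigma$ be the set of $\sigma\in\C$ such that one of $\sigma,\sigma+1$ is not spherical or $A_{\sigma+1,\sigma}$ is not invertible.

\begin{Lem}\label{Lem:Sigma}
\begin{enumerate}
\item $\Hc_\sigma$ is simple if $\sigma=0$ or $\sigma\notin\Q$.
\item If $\Hc_\sigma$ and $\Hc_{\sigma+1}$ are simple, then $\sigma\notin\Sigma$. The set $\Sigma$ is a finite subset of $\Q$, and $\mathbf{H}e\mathbf{H}$ contains a nonzero polynomial in $\boldsymbol{\sigma}$.
\item The product map $A_{\rho'',\rho'}\otimes_{A_{\rho'}}A_{\rho',\rho}\to A_{\rho'',\rho}$ is bijective if one of the factors is invertible.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The algebra $\Hc_\sigma$ is prime, so its quotient by a proper nonzero ideal has level $k\geqslant1$. Proposition \ref{Prop:mult} and (\ref{eq:Z}) then give $\sigma\sum_s\chi(s)\eta(s)=-k\eta(1)\neq0$.

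(2) On either side $A_{\sigma+1,\sigma}$ is torsion free of rank one. So its trace ideal is nonzero and, by simplicity, it is a generator. Its endomorphism algebra on either side is the algebra acting on the other side, because $\End_R(\Rc_1)=R$. A generator is projective over its endomorphism algebra, so the bimodule is invertible. By (1) and the Lefschetz principle, $\mathbf{H}\otimes_{\C[\boldsymbol{\sigma}]}\C(\boldsymbol{\sigma})$ is simple. So the same argument applies over $\C(\boldsymbol{\sigma})$, and the remaining claims follow.

(3) The map is surjective since $\Rc$ is generated in degree one. On one of the two sides its source is torsion free of rank one, so it is injective.
\end{proof}

\subsection{The action on characters}\label{SS_char}
Let $H$ be one of the algebras $H_c$ or $\mathbf{H}$, and let $B$ be a finitely generated right $H$-module with a commuting left action of $\Gamma$. Lifting a graded resolution of $\gr B$, we get a finite resolution of $B$ by modules $E_j\otimes_\Gamma H$, where the $E_j$ are finite dimensional $\Gamma$-bimodules. We call $\sum(-1)^jE_j\otimes_\Gamma\bullet$ the {\it operator of $B$} on $K(\Gamma)$. By Quillen's theorem on $K_0$ of filtered algebras, it does not depend on the resolution. It sends $[L]$ to $[B\otimes^L_HL]$ for finite dimensional $L$, and it is multiplicative on invertible bimodules.

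Let $\Lc$ be the operator of $\mathbf{B}_1$. If $\sigma$ and $\sigma+m$ are spherical, then $\mathbf{B}_m$ is flat over $\C[\boldsymbol{\sigma}]$ near $\sigma$, so $B_{\sigma+m,\sigma}$ and $\mathbf{B}_m$ have the same operator. Taking $\sigma$ irrational, we see that $\Lc$ is invertible and that this common operator is $\Lc^m$.

\begin{Lem}\label{Lem:period}
The set of levels of the nonzero quotient algebras of $\Hc_\sigma$ depends only on $\sigma+\Z$. Hence $\Hc_\sigma$ is not simple for $\sigma\in\Sigma+\Z$, and $\Sigma\cap\Z=\varnothing$.
\end{Lem}
\begin{proof}
Let $\Hc_\sigma/I$ have level $k$. The $\Hc_{\sigma+1}$-$\Hc_\sigma$-bimodules $N_j=\Tor_j^{\mathbf{H}}(\mathbf{B}_1,\Hc_\sigma/I)$ are finitely generated on both sides and have level at least $k$. Moreover,
$$\sum(-1)^j\eta_k(N_j)=\Lc\eta_k(\Hc_\sigma/I)\neq0.$$
So some $N_j$ has level $k$, and so does the quotient of $\Hc_{\sigma+1}$ by its left annihilator. For the opposite direction interchange left and right. The last two claims now follow from Lemma \ref{Lem:Sigma}.
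\end{proof}

\begin{Prop}\label{Prop:shift}
After replacing $\chi$ with a multiple, $z_{\Lc\xi}(u)=z_\xi(u-1)$ for all $\xi$.
\end{Prop}
\begin{proof}
{\it Step 1.} The bimodule $B=B_{m,0}$ is invertible, since $\Sigma\cap\Z=\varnothing$. So $B_\dagger$ is invertible for every parabolic $\uG$. Let $\underline{\Lc}_m$ be its operator. We claim that
\begin{equation}\label{eq:ind}
\Lc^m\circ\Ind=\Ind\circ\underline{\Lc}_m.
\end{equation}
Let $G$ be the $\Hb$-module supported on the reduced orbit of $b$ whose fiber at $b$ is a $\uG$-module $\tau$. Then $[G]=\Ind\tau$, so $[\gr B\otimes^L_{\Hb}G]=\Lc^m\Ind\tau$. Computing the same tensor product by means of (\ref{eq:slice}) gives $\Ind\underline{\Lc}_m\tau$.

{\it Step 2.} A Morita equivalence takes the regular bimodule to the regular bimodule. By the Koszul resolution, the class of the regular bimodule in $K(\uG)\otimes K(\uG)$ is the Gram matrix of the form
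$$(\xi,\xi')\mapsto\frac1{|\uG|}\sum_{\gamma\in\uG}\xi(\gamma^{-1})\xi'(\gamma)\det\nolimits_{V/V^{\uG}}(1-\gamma).$$
So $\underline{\Lc}_m$ preserves this form. The form is positive semidefinite, and its radical consists of the functions vanishing on the elements of the same rank as $\uG$. Thus, modulo the radical, all $\underline{\Lc}_m$ lie in the finite isometry group of a definite lattice.

Let $F_k$ be the space of class functions on $\Gamma$ supported on the elements of rank at most $k$. It is spanned by the functions induced from parabolic subgroups of rank at most $k$. By (\ref{eq:ind}), $\Lc$ preserves $F_k$ and has finite order on $F_k/F_{k-1}$. Replacing $\chi$ with $m\chi$ replaces $\Lc$ with $\Lc^m$. So we may assume that $\Lc$ is the identity on every $F_k/F_{k-1}$.

{\it Step 3.} It suffices to consider $\xi=\Ind\underline{\xi}$, where $\uG$ has rank $k$ and $\underline{\xi}$ is supported on the elements of rank $k$. Then $z_\xi(u)=\lambda u^k$ for some $\lambda$. The function $\underline{\xi}$ extends to a trace on $\underline{\Hc}_0$, by \cite{AFLS}. Transporting this trace along $(B_{1,0})_\dagger$, we get a trace on $\underline{\Hc}_1$ that restricts to $\underline{\Lc}_1\underline{\xi}$. By (\ref{eq:ind}) and Lemma \ref{Lem:Pf}, $z_{\Lc\xi}(u)=\lambda'(u-1)^k$ for some $\lambda'$. Since $\Lc\xi-\xi\in F_{k-1}$, the difference $z_{\Lc\xi}-z_\xi$ has degree less than $k$. So $\lambda'=\lambda$.
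\end{proof}

From now on $\chi$ is as in Proposition \ref{Prop:shift}.

\begin{Cor}\label{Cor:big}
For $\xi\in K(\Gamma)$ the polynomial $z_\xi$ takes integer values on $\Z$. If $M$ is an HC $\Hc_\rho$-$\Hc_\sigma$-bimodule of level $k$, then $\mu_k(M)\geqslant|\sigma|^k/k!$.
\end{Cor}
\begin{proof}
We have $z_\xi(-m)=(\Lc^m\xi)(1)$. So, by Proposition \ref{Prop:mult}, the polynomial $\mu_k(M)(1-u/\sigma)^k$ is integer valued. Its leading coefficient is therefore at least $1/k!$ in absolute value.
\end{proof}

\subsection{Wall-crossing}\label{SS_WC}
Fix $N$ with $\Sigma\subset(-N,N)$.

\begin{Prop}\label{Prop:WC}
Let $\sigma\geqslant N$ and $\sigma'\leqslant-N$ be rational, with $d=\sigma-\sigma'\in\Z$, and put $T=B_{\sigma,\sigma'}$.
\begin{enumerate}
\item The functors $T\otimes^L\bullet$ and $\RHom(T,\bullet)$ are mutually inverse derived equivalences.
\item The bimodule $\Ext^j(T,\Hc_{\sigma'})$, computed for right modules, has level at least $j$.
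\item If $I\subset\Hc_\sigma$ is a two-sided ideal, then $\Tor_j(\Hc_\sigma/I,T)=0$ for $j<\ell(\Hc_\sigma/I)$.
\end{enumerate}
\end{Prop}
\begin{proof}
Both parameters are spherical, so we may pass between the algebras $\Hc$ and $A$.

{\it Step 1.} Consider the $\Ab$-modules on which $\boldsymbol{\sigma}$ is diagonalizable with eigenvalues in $\sigma+\Z$. The modules $\Phi_\rho=\bigoplus_{m\geqslant0}A_{\rho+m,\rho}$ are projective in this category, and $\gr\Phi_\rho=\Rc$. All $A_{\sigma+m,\sigma}$ are invertible, so the functor $\Phi_\sigma\otimes_{A_\sigma}\bullet$ is exact. Hence, for a finitely generated $A_\sigma$-module $M$ and $m\geqslant0$,
$$\Ext^i_{A_\sigma}(M,A_{\sigma,\sigma-m})=\Ext^i(\Phi_\sigma\otimes M,\Phi_{\sigma-m}).$$
Choose a good filtration on $\Phi_\sigma\otimes M$ and let $\mathcal{M}$ be the associated graded $\Rc$-module. A free resolution of $\mathcal{M}$ lifts to a resolution by sums of the $\Phi_\rho$. So, for a good filtration,
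\begin{equation}\label{eq:sub}
\gr\Ext^i_{A_\sigma}(M,A_{\sigma,\sigma-m})\text{ is a subquotient of }\Ext^i_{\Rc}(\mathcal{M},\Rc)_m.
\end{equation}

{\it Step 2.} Take $M=A_{\sigma,\sigma'}$. By Lemma \ref{Lem:Sigma}(3), we can take $\mathcal{M}=\Rc_{\geqslant d}(d)$. Then (\ref{eq:sub}) says that $\gr\Ext^i_{A_\sigma}(A_{\sigma,\sigma'},A_{\sigma,\rho})$ is a subquotient of $\Ext^i_{\Rc}(\Rc_{\geqslant d},\Rc)_{\sigma'-\rho}$. The former $\Ext$ does not change when $\sigma$ is increased by an integer. The latter equals $H^i(Y,\Oc(\sigma'-\rho))$ for $d\gg0$, by Serre's theorem.

For $\rho=\sigma'$ we get $\Ext^{>0}(T,T)=0$, while $\End(T)$ is given by the right action of $\Hc_{\sigma'}$ because $\End_R(\Rc_d)=R$. For $\rho=\sigma$ we get $\ell(\Ext^i(T,\Hc_\sigma))\geqslant i$, by semismallness. The same arguments apply to right modules, because all $A_{\sigma',\sigma'-m}$ are invertible. This proves (2). Since both algebras have finite global dimension, it also shows that $T$ is a tilting bimodule in the sense of \cite{Mi}, whence (1).

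{\it Step 3.} Let $M$ be an HC $\Hc_\sigma$-bimodule of level at least $k$ and let $i>k$. We claim that $\Ext^i(M,T)$ has level greater than $k$.

Put $E_m=\Ext^i(M,B_{\sigma,\sigma-m})$. For $m\geqslant d$ these HC bimodules differ by tensoring with invertible ones. So if the claim fails, all of them have level $k$, and $\mu_k(E_m)\geqslant|\sigma-m|^k/k!$ by Corollary \ref{Cor:big}.

On the other hand, apply (\ref{eq:sub}) to $eM$, with $\mathcal{M}$ a quotient of $\Rc\otimes_R\gr eM$. The sheaf on $Y$ defined by $\Ext^i_{\Rc}(\mathcal{M},\Rc)$ lives over the support of $M$. Its own support has dimension at most $2n-i$, because $Y$ is Gorenstein. So the fiber of this support over a point of codimension $2k$ has dimension at most $2k-i<k$, and $\mu_k(E_me)=O(m^{k-1})$. Write a nonzero polynomial in $\boldsymbol{\sigma}$ as $\sum_{j=1}^Ca_jeb_j$ in $\mathbf{H}$. For large $m$ this exhibits the left module $E_m$ as a quotient of $(E_me)^{\oplus C}$. Thus $\mu_k(E_m)=O(m^{k-1})$, a contradiction.

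{\it Step 4.} Let $M$ be an HC $\Hc_\sigma$-bimodule of level $k$. We claim that $\Tor_j(M,T)$ has level greater than $k$ for $j<k$.

Let $D$ be the complex $\RHom(M,\Hc_\sigma)$ computed for right modules, so that $M\otimes^LT=\RHom(D,T)$. Passing to associated graded modules over $SV$, we see that $H^l(D)=0$ for $l<2k$ and that $\ell(H^l(D))\geqslant l/2$. So, up to bimodules of level greater than $k$, the only contribution to $\Tor_j(M,T)$ is $\Ext^{2k-j}(H^{2k}(D),T)$. Now use Step 3.

{\it Step 5.} Suppose that (3) fails, and take the smallest $j$ for which $M=\Tor_j(\Hc_\sigma/I,T)$ is nonzero. Let $I'\supset I$ be the left annihilator of $M$. Then $\Hc_\sigma/I'$ and $M$ have the same level, which is greater than $j$. By the minimality of $j$,
$$\Tor_j(\Hc_\sigma/I',T)=M/I'M=M.$$
This contradicts Step 4.
\end{proof}

\begin{Cor}\label{Cor:simple}
$\Hc_\sigma$ is simple if and only if $\sigma\notin\Sigma+\Z$.
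\end{Cor}
\begin{proof}
By Lemmas \ref{Lem:Sigma} and \ref{Lem:period}, it remains to consider a rational $\sigma\geqslant N$ outside $\Sigma+\Z$. Then $T$ is invertible. For a nonzero ideal $I$, Proposition \ref{Prop:WC}(3) gives $IT=T$, so $I=\Hc_\sigma$.
\end{proof}

\section{Reduction modulo primes}\label{S_mod}
\subsection{Content of the section and conventions}
In characteristic $p$ every rational parameter is an integer, so it can be reached from $0$ by translations. We follow the simple modules along this path and show that they change by the reflections of Subsection \ref{SS_refl}. This is done in Subsection \ref{SS_seeds}, after two preparatory subsections.

Fix an ultrafilter on the set of primes that contains $\{p\mid p\equiv1\bmod D\}$ for every $D$. The words ``almost all'' and all limits refer to it. Let $W_p$ be the ring of Witt vectors of $\overline{\F}_p$. The ultraproduct of the $W_p$ is a henselian local ring whose residue field is algebraically closed, of characteristic $0$ and of the cardinality of the continuum. We identify $\C$ with a coefficient field of this ring.

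Any finite collection of finitely presented objects over $\C$ then has a form over $W_p$, and a reduction over $\overline{\F}_p$, for almost all $p$. Generic freeness, applied to associated graded modules, shows that reduction commutes with taking the cohomology of a given finite complex of finitely generated modules. So Subsection \ref{SS_t} for a given seed, and Proposition \ref{Prop:WC} for given $T$ and $I$, remain valid for almost all $p$.

The bimodule $\mathbf{B}_1$ becomes invertible after inverting a polynomial. We treat separately the finitely many zeros of this polynomial that lie outside $\Sigma$. It follows that, for almost all $p$, over both $\overline{\F}_p$ and $W_p[1/p]$, the specialization of $\mathbf{B}_1$ at every point outside the image of $\Sigma$ is invertible and has operator $\Lc$.

\subsection{Asymptotic characters}
\begin{Prop}\label{Prop:asym}
Let $c\in\cf$, and let $L_p$ be irreducible finite dimensional modules over the reductions of $H=H_c$. Let $Q\subset H$ consist of the elements whose reductions kill almost all $L_p$. Then $Q$ is a prime ideal and
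$$\lim\frac{[L_p]}{\dim L_p}=\frac{\eta_k(H/Q)}{\mu_k(H/Q)},\qquad k=\ell(H/Q).$$
If $k=n$, then almost all $L_p$ are reductions of one irreducible finite dimensional $H$-module.
\end{Prop}
\begin{proof}
If a two-sided ideal is not contained in $Q$, then its reduction maps $L_p$ onto itself for almost all $p$. This shows that $Q$ is prime. If $k=n$, then $H/Q$ is a matrix algebra, which gives the last claim.

For a finitely generated right $H$-module $M$ with reductions $M_p$ put
$$\rk M:=\lim\frac{\dim(M_p\otimes L_p)}{\dim L_p},$$
the tensor product being over the reduction of $H$. This function is additive on direct sums, subadditive on right exact sequences, and does not increase under passing to quotients. It is at most $1$ on cyclic modules. Also $\rk M=\rk M/MQ$, and $\rk M=0$ if the annihilator of $M$ is not contained in $Q$.

We claim that $\rk M=0$ if $\ell(M)>k$. The argument is modeled on the proof that holonomic modules over a Weyl algebra are cyclic, compare \cite{St}. By noetherian induction we may assume that all proper quotients of $M$ have $\rk=0$. We may also assume that the annihilator of $M$ lies in $Q$. Given $x_1,\ldots,x_{j-1}\in M$, let $I_j$ be the right ideal annihilating all of them. Since $\ell(H/I_j)>k$, we have $I_j\not\subset Q$. So we can pick $x_j\in M$ with $x_jI_j\neq0$. The module $M^{\oplus l}/(x_1,\ldots,x_l)H$ has a filtration with quotients $M/x_jI_j$. Hence $l\rk M\leqslant1$ for all $l$, which proves the claim.

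Now let $M$ be any finitely generated right $H/Q$-module. By Goldie's theorem, there are $g>0$, $r\geqslant0$ and homomorphisms in both directions between $M^{\oplus g}$ and $(H/Q)^{\oplus r}$ with torsion cokernels. Torsion modules have level greater than $k$. So
$$\rk M=r/g=\mu_k(M)/\mu_k(H/Q).$$
It remains to take $M=\Hom_\Gamma(\tau,H/Q)$ for $\tau\in\Irr\Gamma$.
\end{proof}

The proof works equally for any presentation of $\C$ as an ultraproduct of algebraically closed fields. We will use this in Subsection \ref{SS_proof2}.

\subsection{The equivalences $\Theta_m$}\label{SS_Theta}
Let $w_p$ be the class function $\gamma\mapsto p^{\dim V^\gamma/2}$. By Lemma \ref{Lem:Pf}(1),
\begin{equation}\label{eq:Weil}
z_{w_p\xi}(u)=p^nz_\xi(u/p).
\end{equation}
The next lemma is well known, compare \cite{BK}.

\begin{Lem}\label{Lem:Weyl}
Over $\overline{\F}_p$, for almost all $p$, the category of finite dimensional $\Hb$-modules is equivalent to that of finite dimensional $\Hc_0$-modules, by a functor that multiplies characters by $w_p$. It extends to the derived categories of bounded complexes with finite dimensional cohomology.
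\end{Lem}
\begin{proof}
We may assume that $p\equiv1\bmod|\Gamma|$, so that $V$ is isomorphic to its Frobenius twist. The Weyl algebra of $V$ is an Azumaya algebra over its center, which is then identified with $SV$. Its fiber at $0$ is $\End(U)$, with $\dim U=p^n$ prime to $|\Gamma|$. So the projective action of $\Gamma$ on $U$ has a unique linear lift of determinant one. Diagonalizing $\gamma$, we identify $U$ with the truncated polynomial ring $\overline{\F}_p[x_1,\ldots,x_n]/(x_i^p)$ and find that $[U]=w_p$. The fiber at any other point is obtained from this one by a translation commuting with the stabilizer of the point. The splitting lifts equivariantly to the completion at each $\Gamma$-orbit, by lifting idempotents. So the completions of $\Hb$ and $\Hc_0$ at each orbit are Morita equivalent, by functors with the required property.
\end{proof}

Let $a_1<a_2<\ldots$ be the positive elements of $\Sigma+\Z$, and put $a_0=0$. If $\Sigma$ is empty, put $a_1=\infty$ and omit everything below that refers to this point. For $r>0$ choose $\sigma_r\geqslant N$ and $\sigma'_r\leqslant-N$ in $a_r+\Z$, and put $\sigma'_0=0$. Consider the intervals of integers
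$$\mathcal{I}_r:=[\sigma_{r+1}-pa_{r+1},\ \sigma'_r-pa_r].$$
Only finitely many $r$ are considered at a time. The endpoints are integers for almost all $p$, since $p\equiv1$ modulo the denominators.

An integer $m\leqslant0$ that is congruent to $b\in\Sigma$ modulo $p$ has the form $b-pa$ with $a\in b+\Z$. Here $a>0$ for almost all $p$, because $\Sigma\cap\Z=\varnothing$. As $|b|<N$, such an $m$ lies in a gap between two of the intervals. So, modulo $p$, the bimodules $B_{m+1,m}$ are invertible within each $\mathcal{I}_r$. The two ends of the $r$th gap are congruent to $\sigma_r$ and $\sigma'_r$.

Start with the equivalence of Lemma \ref{Lem:Weyl} and decrease $m$ from $0$. Within the intervals use the inverses of the Morita equivalences, and across the $r$th gap use $\RHom(B_{\sigma_r,\sigma'_r},\bullet)$. For $m\in\mathcal{I}_r$ we obtain a functor $\Theta_m$ from the reduction $\Dc_p$ of $\Dc$ to the derived category of $\Hc_m$-modules over $\overline{\F}_p$. It is an equivalence onto an orthogonal direct summand of the category of bounded complexes with finite dimensional cohomology. Such a summand is closed under truncations and composition factors. We have $[\Theta_mG]=\Lc^m(w_p[G])$. So Proposition \ref{Prop:shift} and (\ref{eq:Weil}) give
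\begin{equation}\label{eq:dim}
z_{[\Theta_mG]}(u)=p^nz_{[G]}\Bigl(\frac{u-m}{p}\Bigr).
\end{equation}

\subsection{Seeds and simple modules}\label{SS_seeds}
Let $P^0$ be the initial seed. Given $P^r$, write $\alpha_i$, $S_i$ and $z_i=z_{\alpha_i}$ for its data, and let $k_i$ be the order of $z_i$ at $a_{r+1}$. Let $P^{r+1}$ be the reflection of $P^r$ of type $(k_i)$. This makes sense by assertion (2) below.

\begin{Prop}\label{Prop:seeds}
The following hold for every $r$.
\begin{enumerate}
\item For almost all $p$ and all $m\in\mathcal{I}_r$, the functor $\Theta_m$ is t-exact for the t-structure of $P^r$. In particular, the $\Theta_mS_i$ are irreducible modules.
\item The polynomials $z_i$ are positive on $(a_r,a_{r+1})$.
\item Let $a=a_{r+1}$, $\sigma=\sigma_{r+1}$, and $L_{i,p}=\Theta_{\sigma-pa}S_i$. Let $Q_i\subset\Hc_\sigma$ be the prime ideal attached to the modules $L_{i,p}$ by Proposition \ref{Prop:asym}. Then $\ell(\Hc_\sigma/Q_i)=k_i$.
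\end{enumerate}
\end{Prop}
\begin{proof}
Assertion (1) is clear for $r=0$. We assume it for $r$, and deduce (2), (3), and then (1) for $r+1$.

{\it Step 1.} Let $x\in(a_r,a_{r+1})$ and $m_p=-\lfloor px\rfloor$. The residues of the $m_p$ define a number $\rho\in\C$. For every $j\in\Z$ we have $m_p+j\in\mathcal{I}_r$ for almost all $p$, so $\rho\notin\Sigma+\Z$. By Corollary \ref{Cor:simple}, $\Hc_\rho$ is simple. Put $L_p=\Theta_{m_p}S_i$. Propositions \ref{Prop:asym} and \ref{Prop:mult}, with $k=0$, show that the polynomials $z_{[L_p]}/\dim L_p$ tend to the constant $1$. By (\ref{eq:dim}), their value at $px+m_p\in[0,1)$ is a positive multiple of $z_i(x)$. This proves (2).

{\it Step 2.} By (\ref{eq:dim}),
$$\frac{z_{[L_{i,p}]}(u)}{\dim L_{i,p}}=\frac{z_i(a+(u-\sigma)/p)}{z_i(a-\sigma/p)}\longrightarrow\Bigl(1-\frac u\sigma\Bigr)^{k_i}.$$
By Propositions \ref{Prop:asym} and \ref{Prop:mult}, the limit is also $(1-u/\sigma)^{\ell(\Hc_\sigma/Q_i)}$. This proves (3).

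{\it Step 3.} Put $\sigma'=\sigma'_{r+1}$ and $T=B_{\sigma,\sigma'}$. We compare two t-structures on $\Dc_p$. Let $\Dc_1^{\geqslant0}$ refer to that of $P^{r+1}$, and $\Dc_2^{\geqslant0}$ to the one pulled back along $\Theta_{\sigma'-pa}$.

The module $L_{i,p}$ is killed by the reduction of $Q_i$, so modulo $p$ we have
$$\RHom_{\Hc_\sigma}(T,L_{i,p})=\RHom_{\Hc_\sigma/Q_i}(\Hc_\sigma/Q_i\otimes^LT,L_{i,p}).$$
By (3) and Proposition \ref{Prop:WC}(3), this complex has no cohomology in degrees less than $k_i$. So $S_i[k_i]\in\Dc_2^{\geqslant0}$. By Lemma \ref{Lem:tilt}, $\Dc_1^{\geqslant0}$ is generated under extensions by the $S_i[j]$ with $j\leqslant k_i$. Hence $\Dc_1^{\geqslant0}\subset\Dc_2^{\geqslant0}$.

Conversely, let $L'$ be a module in the image of $\Theta_{\sigma'-pa}$. Let $T^\vee=\RHom(T,\Hc_{\sigma'})$, computed for right modules, so that $T\otimes^LL'=\RHom(T^\vee,L')$. Then $\Tor_j(T,L')$ is filtered by subquotients of the modules $\Ext^{l-j}(H^l(T^\vee),L')$ with $l\geqslant j$. Such a module is killed by the reduction of the right annihilator $I_l$ of $H^l(T^\vee)$, and $\ell(\Hc_\sigma/I_l)\geqslant l$ by Proposition \ref{Prop:WC}(2). If $k_i<l$, then $I_l\not\subset Q_i$, so $I_l$ does not kill $L_{i,p}$ for almost all $p$. There are only finitely many pairs $(i,l)$ to consider. Thus, for almost all $p$ and every $L'$, the module $\Tor_j(T,L')$ has only composition factors $L_{i,p}$ with $k_i\geqslant j$. By Lemma \ref{Lem:tilt}, $\Dc_2^{\geqslant0}\subset\Dc_1^{\geqslant0}$.

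So the two t-structures coincide. The functors $\Theta_m$, $m\in\mathcal{I}_{r+1}$, differ by Morita equivalences, and (1) follows for $r+1$.
\end{proof}

\section{Proofs of the main theorems}\label{S_proofs}
\subsection{Content of the section}
Proposition \ref{Prop:seeds} speaks about the large parameter $\sigma_{r+1}$, while we need the parameter $a_{r+1}$ itself. Subsection \ref{SS_proj} restricts the characters that can occur there. Subsection \ref{SS_rot} gives a way to construct modules with a prescribed character. The last two subsections prove the theorems.

\subsection{Projective modules}\label{SS_proj}
Fix a rational $a>0$. A {\it deformation} of $P_i$ is a graded perfect complex over the $\C[t]$-algebra $H_{t,ta\chi}$, $\deg t=2$, that specializes to $P_i$ at $t=0$. We denote its specialization at $t=1$ by $\widehat{P}_i$.

Suppose that all $\widehat{P}_i$ for some seed are projective $\Hc_a$-modules. Since $(\alpha_i)$ is the basis dual to $([P_i])$, for a finite dimensional module $L$ and a quotient algebra $\Hc_a/I$ of level $k$ we have
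\begin{align}
[L]&=\sum_i\dim\Hom(\widehat{P}_i,L)\,\alpha_i,\label{eq:L}\\
\eta_k(\Hc_a/I)&=\sum_i\mu_k\bigl(\Hom(\widehat{P}_i,\Hc_a/I)\bigr)\,\alpha_i.\label{eq:eta}
\end{align}

\begin{Prop}\label{Prop:proj}
If $a>a_r$, then the members of $P^r$ have deformations such that the $\widehat{P}_i$ are projective $\Hc_a$-modules whose sum is a generator.
\end{Prop}
\begin{proof}
This is clear for $r=0$. Assume it for $P=P^r$, let $a>a_{r+1}$, and let $k_i$ be the orders at $a_{r+1}$.

First, the modules $\widehat{P}_i$ with $k_i=0$ already generate. Otherwise their trace ideal $I$ is proper. Let $k$ be the level of $\Hc_a/I$ and $\eta=\eta_k(\Hc_a/I)$. By (\ref{eq:eta}), $\eta$ is a combination of the $\alpha_i$ with $k_i>0$, so $z_\eta(a_{r+1})=0$. But $z_\eta$ is a nonzero multiple of $(1-u/a)^k$ by Proposition \ref{Prop:mult}, a contradiction.

Now consider one of the mutations that make up the reflection, say at $J$, and suppose that the claim holds before it. The indices with $k_i=0$ never belong to $J$. By the graded Nakayama lemma, deformations of the members of a seed have no higher $\Ext$'s between them. So the approximation $P_i\to E_i$ lifts to the deformations, and the cone of the lift is a deformation of the new object $P'_i$. For the same reason $\Ext^1(\widehat{P}'_i,\widehat{P}_j)=0$ for $j\notin J$. Hence every homomorphism $\widehat{P}_i\to\widehat{P}_j$, $j\notin J$, factors through $\widehat{E}_i$. Since $\widehat{P}_i$ is a direct summand of a sum of such $\widehat{P}_j$, the map $\widehat{P}_i\to\widehat{E}_i$ is split injective. So $\widehat{P}'_i$ is a projective module.
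\end{proof}

\subsection{Rotation}\label{SS_rot}
Give $\pf$ the real structure $\overline{(t,c)}=(\bar t,\ s\mapsto\overline{c(s^{-1})})$, for which rational parameters are real. Choose a $\Gamma$-invariant quaternionic structure on $V$, that is, an antilinear map $\jmath$ with $\jmath^2=-1$, $\omega(\jmath v,\jmath w)=\overline{\omega(v,w)}$ and $\omega(v,\jmath v)>0$ for $v\neq0$.

Let $U$ be a finite dimensional unitary $\Gamma$-module. For $x\in(V^*\otimes\End U)^\Gamma$ define $y$ in the same space by $y(v)=x(\jmath v)^\dagger$. For $\pb\in\pf$ and a real $\rb\in\pf$, consider the following equations in $\bigwedge V^*\otimes\End U$:
\begin{equation}\label{eq:HK}
x^2=\kappa_{\pb},\qquad xy+yx=\kappa_{\rb}.
\end{equation}
The first one says that $x$ makes $U$ an $H_{\pb}$-module. For an $\End U$-valued $2$-form $\beta$ put $\beta^*(v,w)=\beta(\jmath v,\jmath w)^\dagger$. One checks directly that $\kappa_{\pb}^*=\kappa_{\bar\pb}$, $(x^2)^*=-y^2$ and $(xy+yx)^*=xy+yx$. So (\ref{eq:HK}) is equivalent to
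\begin{equation}\label{eq:twistor}
(\lambda x+\nu y)^2=\kappa_{\lambda^2\pb+\lambda\nu\rb-\nu^2\bar\pb}\qquad\text{for all }\lambda,\nu\in\C.
\end{equation}

Suppose that
\begin{equation}\label{eq:Chern}
Z_{[U]}((1,0)+\nu\rb)\text{ does not depend on }\nu.
\end{equation}
We regard $x$ as a representation of the McKay quiver. The equation
\begin{equation}\label{eq:moment}
(xy+yx-\kappa_{\rb})\,\omega^{n-1}=0
\end{equation}
says that $\sum[x(v_i),x(v_i)^\dagger]$, the sum over an orthonormal basis, equals a certain self-adjoint central element of $\C\Gamma$. This is the moment map equation for a real weight $\theta_{\rb}$ on $K(\Gamma)$, and (\ref{eq:Chern}) gives $\theta_{\rb}([U])=0$.

\begin{Lem}[compare \cite{Gr2}]\label{Lem:rot}
Assume (\ref{eq:Chern}). If $U$ has an $H_{\pb}$-module structure that is $\theta_{\rb}$-semistable, for example an irreducible one, then (\ref{eq:HK}) has a solution on $U$.
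\end{Lem}
\begin{proof}
By King's theorem, \cite[Section 6]{Ki}, the closure of the $\operatorname{Aut}_\Gamma(U)$-orbit of the given structure contains a solution $x$ of (\ref{eq:moment}). It still satisfies $x^2=\kappa_{\pb}$. Put $\beta=xy+yx-\kappa_{\rb}$. This form is primitive and $\beta^*=\beta$. For $n=1$ we are done.

Let $n\geqslant2$. We have $y^2=-\kappa_{\bar\pb}$, so (\ref{eq:central}) gives
$$\beta^2=[x,yxy]-\kappa_{\bar\pb}x^2+\kappa_{\pb}y^2-2[x,y\kappa_{\rb}]+\kappa_{\rb}^2.$$
All terms but the last are supercommutators. Hence $\tr(\beta^*\beta\,\omega^{n-2})=\tr(\kappa_{\rb}^2\omega^{n-2})$, which is zero by (\ref{eq:Chern}). The Hermitian form $\phi\mapsto\phi^*\phi\,\omega^{n-2}$ on scalar primitive $2$-forms is nondegenerate and invariant under the compact symplectic group, which acts on them irreducibly. So this form is definite. Applying this to the matrix entries of $\beta$, we get $\beta=0$.
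\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}\label{SS_proof1}
The case $c=0$ is trivial. Otherwise write $c=a\chi$ with $a>0$ rational and $\chi$ as above. Using $\chi$ in place of $c$ only rescales the variable $u$. Let $r$ be such that $a_r<a\leqslant a_{r+1}$. We use the seed $P^r$, and now $k_i$ denotes the order of $z_i$ at $a$.

{\it Step 1.} By Proposition \ref{Prop:seeds}(2), all $z_i$ are positive just to the left of $a$. So a combination $\sum d_iz_i$ with $d_i\geqslant0$, not all zero, has order $\min\{k_i\mid d_i>0\}$ at $a$. By Proposition \ref{Prop:proj}, (\ref{eq:eta}) and Proposition \ref{Prop:mult}, the level of any nonzero quotient algebra of $\Hc_a$ is therefore one of the $k_i$. Conversely, each $k_i$ is such a level. This is trivial if $a<a_{r+1}$, and follows from Proposition \ref{Prop:seeds}(3) and Lemma \ref{Lem:period} if $a=a_{r+1}$. The level of a quotient algebra is attained by one of its prime quotients.

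The algebra $\Hc_{a_{r+1}}$ is not simple, so some $z_i$ does vanish at $a_{r+1}$. Together with Proposition \ref{Prop:seeds}(2) this shows that $a_1,a_2,\ldots$ are exactly the walls of Subsection \ref{SS_refl}, and that the $P^r$ are the seeds constructed there. This proves the opening claims of the theorem and assertions (2), (3).

{\it Step 2.} Let $L$ be a nonzero finite dimensional $\Hc_a$-module. By Lemma \ref{Lem:Pf}(3), $z_{[L]}$ has order $n$ at $a$. So (\ref{eq:L}) expresses $[L]$ as a combination, with nonnegative integer coefficients, of the $\alpha_i$ with $k_i=n$. It now suffices to construct a module with character $\alpha_i$ for each such $i$. Indeed, this module is then irreducible, and by Lemma \ref{Lem:Pf}(4) there are no other irreducible finite dimensional modules.

{\it Step 3.} Let $k_i=n$, so that $a=a_{r+1}$, and put $\sigma=\sigma_{r+1}$. By Propositions \ref{Prop:seeds}(3) and \ref{Prop:asym}, almost all $L_{i,p}$ are reductions of an irreducible finite dimensional $\Hc_\sigma$-module $L$. Thus $[L]=\Lc^{\sigma-pa}(w_p\alpha_i)$ for almost all $p$.

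Take the form of $L$ over $W_p$ and tensor it $pa-\sigma$ times with the form of $\mathbf{B}_1$. We get an $\Hc_{pa}$-module that is finitely generated over $W_p$. After inverting $p$ each step is a Morita equivalence, since $\sigma\geqslant N$. So we obtain an absolutely irreducible module $\widetilde{L}$ over $W_p[1/p]$, with character $w_p\alpha_i$, that contains an $\Hc_{pa}$-stable lattice $M_0$. Note that $\Hc_{pa}$ reduces to $\Hc_0$ modulo $p$.

{\it Step 4.} Put $\rb=(1,a\chi)$. Since $z_i$ is a multiple of $(u-a)^n$, condition (\ref{eq:Chern}) holds for the character $\alpha_i$. We look for a semistable reduction of $\widetilde{L}$, in the spirit of Langton, \cite{La}. For a stable lattice $M\subset M_0$ put
$$f(M):=\theta_{\rb}\bigl(w_p^{-1}[M_0/M]\bigr),$$
where $[M_0/M]$ is the sum of the characters of the composition factors. We have $f(pM)=f(M)$, because $\theta_{\rb}(\alpha_i)=0$. By Burnside's theorem, the image of $\Hc_{pa}$ contains $p^l\End(M_0)$ for some $l$. So every stable lattice is homothetic to one between $p^lM_0$ and $M_0$, and $f$ takes finitely many values.

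Choose $M$ with $f(M)$ minimal. Then $\theta_{\rb}(w_p^{-1}\bullet)$ is nonnegative on all quotients of $M/pM$. (With the opposite sign convention for stability, take the maximum.) By Lemma \ref{Lem:Weyl}, $M/pM$ corresponds to a $\theta_{\rb}$-semistable $\Hb$-module over $\overline{\F}_p$ with character $\alpha_i$. The ultraproduct of these modules is a $\theta_{\rb}$-semistable $\Hb$-module over $\C$ with character $\alpha_i$.

Apply Lemma \ref{Lem:rot} with $\pb=0$. By (\ref{eq:twistor}), the solution satisfies $(x+y)^2=\kappa_{\rb}$. So $x+y$ defines an $\Hc_a$-module with character $\alpha_i$. This proves (1). \qed

\subsection{Proof of Theorem \ref{Thm:all}}\label{SS_proof2}
For $\alpha\in K(\Gamma)$ let $\pf_\alpha\subset\pf$ be the subspace of translations that preserve $Z_\alpha$. Equivalently, $\pf_\alpha$ is the set of points where $Z_\alpha$ vanishes to order at least $n$. Corollary \ref{Cor:big}, applied to all rational lines, shows that $Z_\alpha$ has rational coefficients. So $\pf_\alpha$ is defined over $\Q$.

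\begin{Lem}\label{Lem:move}
If $\alpha$ is the character of an irreducible finite dimensional $H_{\pb}$-module, then it is the character of an $H_{\qb}$-module for every $\qb\in\pf_\alpha$.
\end{Lem}
\begin{proof}
We use the hyperk\"ahler rotation familiar from quiver varieties. Say that a solution of (\ref{eq:HK}) has type $(\rb,2\operatorname{Re}\pb,2\operatorname{Im}\pb)$. By (\ref{eq:twistor}), the substitutions $x\mapsto\lambda x+\nu y$ with $|\lambda|^2+|\nu|^2=1$ take solutions to solutions and act on types through $\operatorname{SO}(3)$. In particular, the entries of a type can be permuted cyclically.

Choose a real $\rb\in\pf_\alpha$ so general that, for each of the finitely many subcharacters $\alpha'$ of $\alpha$, the inclusion $\rb\in\pf_{\alpha'}$ implies $\pf_\alpha\subset\pf_{\alpha'}$. Lemma \ref{Lem:rot} gives a solution with character $\alpha$ of type $(\rb,2\operatorname{Re}\pb,2\operatorname{Im}\pb)$.

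As long as one entry is $\rb$, either of the other two can be replaced with any real vector of $\pf_\alpha$. To see this, move the entry to be replaced to the first place. Now $x$ defines a module whose parameter has real or imaginary part $\rb/2$. By Lemma \ref{Lem:Pf}(3), each composition factor $U'$ of this module has $\rb\in\pf_{[U']}$, hence $\pf_\alpha\subset\pf_{[U']}$. Apply Lemma \ref{Lem:rot} to each $U'$ with the new first entry, and take the direct sum. After two such replacements we have a solution of type $(\rb,2\operatorname{Re}\qb,2\operatorname{Im}\qb)$.
\end{proof}

\begin{Lem}\label{Lem:finite}
As $c$ runs over a bounded subset of $\cf$, the irreducible finite dimensional $H_c$-modules have only finitely many different characters.
\end{Lem}
\begin{proof}
Otherwise there are irreducible $H_{c_j}$-modules $L_j$ with $c_j$ bounded and $\dim L_j\to\infty$. Identify a nonprincipal countable ultrapower of $\C$ with $\C$ over $\overline{\Q}$, and apply Proposition \ref{Prop:asym} to the $L_j$. The level is less than $n$, because the dimensions are unbounded. By Proposition \ref{Prop:mult}, the functions $[L_j]/\dim L_j$ tend to zero on the elements of rank $n$. However, Lemma \ref{Lem:Pf} shows that
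$$\dim L_j=Z_{[L_j]}(1,0)=Z_{[L_j]}(0,-c_j)$$
is a combination, with bounded coefficients, of the values of $[L_j]$ on those elements. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:all}]
Take a bounded open subset of the real points of $\Pi$. By Lemma \ref{Lem:finite}, finitely many characters $\alpha$ of irreducible modules occur over it. Choose a rational $c'$ in this subset such that $(1,c')$ avoids all those $\pf_\alpha$ that do not contain $\{1\}\times\Pi$. By Lemma \ref{Lem:Pf}(3), this $c'$ has the required property.

Now let $c'$ be any rational point of $\Pi$ with that property. By Lemma \ref{Lem:move}, every character of a finite dimensional $H_{c'}$-module is the character of an $H_c$-module. Conversely, let $\alpha$ be the character of an irreducible finite dimensional $H_c$-module. The rational subspace $\pf_\alpha$ contains $(1,c)$, hence also $(1,c')$. So $\alpha$ is the character of an $H_{c'}$-module. Thus the finite dimensional modules over the two algebras have the same monoid of characters. By Lemma \ref{Lem:Pf}(4), this monoid is freely generated by the irreducible modules of either algebra, and the theorem follows.
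\end{proof}

\end{document}
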